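\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\sE{{\mathcal E}} \def\sF{{\mathcal F}}
\def\bE{{\mathbb E}} \def\bP{{\mathbb P}} \def\bR{{\mathbb R}} \def\bQ{{\mathbb Q}}
\def\eps{\varepsilon} \def\vp{\varphi} \def\1{{\bf 1}}
\def\<{\langle} \def\>{\rangle}
\def\VD{\mathrm{VD}} \def\PI{\mathrm{PI}} \def\CP{\mathrm{Cap}}
\def\Gcap{\mathrm{Gcap}} \def\CS{\mathrm{CS}} \def\TJ{\mathrm{TJ}}
\def\UJS{\mathrm{UJS}} \def\WUJS{\mathrm{WUJS}} \def\NDL{\mathrm{NDL}}
\def\HK{\mathrm{HK}} \def\PHI{\mathrm{PHI}} \def\FK{\mathrm{FK}} \def\J{\mathrm{J}}

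\begin{document}
\title{\bf Capacity bounds and heat kernel estimates for symmetric Dirichlet forms with general jump measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider regular Dirichlet forms without killing on volume doubling spaces. Under a tail bound on the jump measure, the Poincar\'e inequality and a capacity upper bound are shown to imply the cut-off Sobolev inequality. Under a further averaging condition, which allows singular jump measures, they are equivalent to a two-sided heat kernel estimate written in terms of the jump measure. For jump kernels of polynomial type this replaces the cut-off Sobolev inequality by the capacity bound in a theorem of Chen, Kumagai and Wang, and removes reverse volume doubling, the chain condition and the ordering of the scale functions. We also prove the conjecture of Kassmann, Kim and Kumagai on processes comparable to a stable process. A conjecture of Murugan is confirmed for two-sided estimates and parabolic Harnack inequalities, and disproved for upper bounds.
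\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}

\subsection{Setting and some history}

Let $(M,d)$ be a separable metric space whose balls are relatively compact, and let $\mu$ be a Radon measure with full support. Let $(\sE,\sF)$ be a regular Dirichlet form on $L^2(M;\mu)$ without killing:
\[
\sE(f,g)=\Gamma_c(f,g)(M)+\int_{M\times M}(f(x)-f(y))(g(x)-g(y))\,J(dx,dy).
\]
Here $\Gamma_c$ is the energy measure of the strongly local part and $J$ is the symmetric jump measure. Either part may vanish and $J$ may be singular. The space may be bounded or disconnected, and $\mu$ may have atoms.

Elements of $\sF$ are taken quasi-continuous. We denote by $X$ the Hunt process, by $\zeta$ its lifetime, and by $M_0$ the complement of a properly exceptional set. A heat kernel is a density $p(t,x,y)$ of the semigroup $P_t$. \emph{Inequalities for heat kernels are meant for every $t>0$ and almost every $(x,y)$.} The conditions named below are defined in Section \ref{s:12}.

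Two-sided heat kernel estimates have stable characterizations involving a cut-off Sobolev inequality. See \cite{BB,GHL} for random walks and diffusions, and \cite{CKW1,GHH1} for pure jump processes. Our starting point is the theorem of Chen, Kumagai and Wang \cite[Theorem 1.13]{CKW3} on forms with both parts. It assumes volume doubling and reverse volume doubling. It also assumes two scale functions with $\phi_c\le\phi_j$ on $(0,1]$ and $\phi_c\ge\phi_j$ on $[1,\infty)$, where $\phi_c$ has lower index greater than one. With $\phi=\phi_c\wedge\phi_j$, it shows that an estimate called $\HK_-(\phi_c,\phi_j)$ is equivalent to $\PI(\phi)+\J_{\phi_j}+\CS(\phi)$. Matching upper and lower bounds are obtained when $M$ is connected and satisfies the chain condition.

Two questions have been pursued since. The first is whether $\CS(\phi)$ can be replaced by an upper bound on capacities. Eriksson-Bique \cite{E} proved this for strongly local forms, settling the resistance conjecture of Grigor'yan, Hu and Lau. Murugan \cite{M} proved it for pure jump forms whose kernel is bounded on both sides at the scale $\phi$. He conjectured the same for diffusions with jumps, for the parabolic Harnack inequality of jump processes, and for heat kernel upper bounds. In those problems the kernel has no lower bound at the scale $\phi$. For upper bounds in the strongly local case there is a counterexample \cite{GSYZ}.

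The second question is which jump measures can be treated. Lighter polynomial tails are studied in \cite{BKKL,CKW4} for pure jump forms, and in \cite{CDW} for diffusions with jumps on $\bR^d$. Less is known for singular measures. Kassmann, Kim and Kumagai \cite{KKK} conjectured that if $J$ is comparable to the jump measure of a non-degenerate symmetric stable process, then the two heat kernels are comparable. Known cases are the isotropic one \cite{CK}, independent coordinates \cite{KKK} and unions of cones \cite{K}. The following special case of our results proves the conjecture.

\begin{example}\label{ex:stable}
Let $0<\alpha<2$, and let $\sigma$ be a probability measure on the unit sphere whose support spans $\bR^d$. Put
\[
\nu(A)=\iint\1_A(r\xi)\frac{dr\,\sigma(d\xi)}{|r|^{1+\alpha}},\qquad
\pi(A)=\frac\alpha2\iint\1_A(r\xi)\frac{dr\,\sigma(d\xi)}{(1+|r|)^{1+\alpha}},
\]
where $r$ ranges over $\bR$. Let $Z$ be the stable process with L\'evy measure $\nu$. Let $\sE$ be a pure jump form on $L^2(\bR^d;dx)$, with the same domain as the form of $Z$, whose jump measure is bounded above and below by constant multiples of $\nu(dy-x)\,dx$. Then
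\begin{equation}\label{e:stable}
p(t,x,y)\simeq t^{-d/\alpha}\,\pi^{*d}\big(B(t^{-1/\alpha}(y-x),1)\big).
\end{equation}
This applies to $Z$ itself, so $p$ is comparable to the heat kernel of $Z$. See \cite{Wa} for earlier estimates of stable densities with general $\sigma$.
\end{example}

The proofs have three main ingredients.
\begin{itemize}
\item[(i)] We localize functions by the Whitney blending of \cite{E}, first used for jump forms in \cite{M}. In our version long jumps are controlled by a tail bound alone.
\item[(ii)] Widman's hole filling \cite{Wi} turns this localization into a Caccioppoli inequality. Arguments of De Giorgi, Nash and Moser then give near-diagonal lower bounds without reverse volume doubling.
\item[(iii)] For upper bounds we attach to each path its own scale, namely the first one at which the path is not unusually fast. Successive exit times, and the use of symmetry to work from both endpoints (compare \cite{BGK}), are familiar tools. The path-dependent scale makes them sharp.
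\end{itemize}

\subsection{Functional inequalities and heat kernel estimates}\label{s:12}

Write $V(x,r)=\mu(B(x,r))$. We use $\lesssim$ for an inequality up to a constant, and $\simeq$ when it holds in both directions. Condition $\VD$ means $V(x,2r)\lesssim V(x,r)$. It gives $d_2>0$ such that
\[
\frac{V(y,R)}{V(x,r)}\lesssim\Big(\frac{d(x,y)+R}r\Big)^{d_2},\qquad 0<r\le R.
\]
A \emph{scale function} is an increasing homeomorphism $\phi$ of $[0,\infty)$ such that, for some $\beta_2\ge\beta_1>0$,
\[
(R/r)^{\beta_1}\lesssim\phi(R)/\phi(r)\lesssim(R/r)^{\beta_2},\qquad 0<r\le R.
\]
We fix one. Let $\sF'=\sF+\bR$, and let the subscript $b$ indicate bounded functions. We write $\sE(f)=\sE(f,f)$, and likewise for other bilinear expressions. Set
\[
\sE_A(f)=\Gamma_c(f)(A)+\int_{A\times A}(f(x)-f(y))^2J(dx,dy)
\]
and $\Gamma(f)(dx)=\Gamma_c(f)(dx)+\int_{y\in M}(f(x)-f(y))^2J(dx,dy)$. The mean of $f$ over $B$ is $f_B$. A \emph{cut-off function} for $U\subset U'$ is an element of $\sF$ with values in $[0,1]$, equal to $1$ on $U$ and to $0$ off $U'$.

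\begin{definition}
Below, $B_s=B(x_0,s)$.
\begin{itemize}
\item[(i)] $\PI(\phi)$: there is $\kappa\ge1$ such that $\int_B(f-f_B)^2d\mu\lesssim\phi(r)\sE_{\kappa B}(f)$ for all balls $B$ of radius $r$ and all $f\in\sF_b$.
\item[(ii)] $\CP(\phi)$: each ball $B$ of radius $r$ has a cut-off function $\chi$ for $B\subset2B$ with $\sE(\chi)\lesssim\mu(B)/\phi(r)$.
\item[(iii)] $\Gcap(\phi)$: for $0<r<R$, $f\in\sF_b'$ and a.e.\ $x_0$ there is $\vp\in\sF$ with $\1_{B_R}\le\vp\lesssim\1_{B_{R+r}}$ and $\sE(f^2\vp,\vp)\lesssim\phi(r)^{-1}\int_{B_{R+r}}f^2d\mu$.
\item[(iv)] $\CS(\phi)$: there is $c\in(0,1]$ such that for $0<r\le R$, $f\in\sF$ and a.e.\ $x_0$, some cut-off function $\vp$ for $B_R\subset B_{R+r}$ satisfies, with $B^*=B_{R+(1+c)r}$,
\[
\int_{B^*}f^2d\Gamma(\vp)\lesssim\int\vp^2d\Gamma_c(f)+\int_{M\times B^*}\vp^2(x)(f(x)-f(y))^2J(dx,dy)+\frac1{\phi(r)}\int_{B^*}f^2d\mu.
\]
\end{itemize}
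\end{definition}

\begin{definition}
In (i) and (ii) we require $J(dx,dy)=J(x,dy)\mu(dx)$. In (iii) and (iv) we require a symmetric density $J(x,y)$ with respect to $\mu\times\mu$.
\begin{itemize}
\item[(i)] $\TJ(\phi)$: $J(x,B(x,r)^c)\lesssim1/\phi(r)$ for all $x$ and $r$.
\item[(ii)] $\WUJS$: $J(x,B(y,r))\lesssim J\big(B(x,r)\times B(y,2r)\big)/V(x,r)$ whenever $0<r\le d(x,y)/10$.
\item[(iii)] $\UJS$: $J(x,y)\lesssim V(x,r)^{-1}\int_{B(x,r)}J(z,y)\mu(dz)$ for a.e.\ $(x,y)$ and all $0<r\le d(x,y)/2$.
\item[(iv)] $\J_\psi$: $J(x,y)\simeq1/\big(V(x,d(x,y))\psi(d(x,y))\big)$. The upper bound alone is $\J_{\psi,\le}$.
\end{itemize}
\end{definition}

It suffices to check (i) and (ii) for a.e.\ $x$, since we may set $J(x,\cdot)=0$ on a null set. Integration shows that $\UJS$ implies $\WUJS$. Under $\VD$, if $\psi\gtrsim\phi$ is a scale function, then $\J_\psi$ implies $\UJS$ and $\TJ(\phi)$. On $\bR^d$, $\WUJS$ holds whenever $J$ is comparable to $\nu(dy-x)\,dx$ for \emph{any} L\'evy measure $\nu$, because $B(y-x,r)\subset B(y-z,2r)$ for $z\in B(x,r)$.

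For $t>0$ and $\rho=\phi^{-1}(t)$ define the symmetric kernel
\[
k_t(x,y)=\begin{cases}\big(V(x,\rho)V(y,\rho)\big)^{-1/2},&d(x,y)\le4\rho,\\[1mm]
\dfrac{t\,J\big(B(x,\rho)\times B(y,\rho)\big)}{V(x,\rho)V(y,\rho)},&d(x,y)>4\rho.\end{cases}
\]
We identify kernels with integral operators with respect to $\mu$, so $k_t^n$ is an $n$-fold composition. Put
\[
H_\theta(t,x,y)=\sup_{n\ge1}\theta^n\,k_{t/n}^n(x,y).
\]
Let $m(t,x,y)$ be the least $n\ge1$ for which there are points $x=x_0,x_1,\dots,x_n=y$ with all $d(x_{i-1},x_i)\le\phi^{-1}(t/n)$. If there is no such $n$, let $m(t,x,y)=\infty$. Given a second function $\phi_j$, put
\[
p^*(t,x,y)=\frac1{V(x,\phi^{-1}(t))}\wedge\left(\frac{e^{-m(t,x,y)}}{V(x,\phi^{-1}(t))}+\frac t{V(x,d(x,y))\phi_j(d(x,y))}\right).
\]

\begin{definition}
\begin{itemize}
\item[(i)] $\HK(\phi,J)$: a heat kernel exists, and for every sufficiently small $\theta>0$ there are $C,\Lambda\ge1$ with
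\[
H_\theta(t,x,y)\le p(t,x,y)\le C H_\theta(\Lambda t,x,y).
\]
\item[(ii)] $\HK^*(\phi,\phi_j)$: a heat kernel exists and, for some $c,C>0$,
\[
c\,p^*(ct,x,y)\le p(t,x,y)\le Cp^*(Ct,x,y).
\]
\item[(iii)] $\NDL(\phi)$: there is $\eps\in(0,1)$ such that for $B=B(x_0,r)$, $0<t\le\phi(\eps r)$ and $f,g\ge0$ vanishing off $B(x_0,\eps\phi^{-1}(t))$, the killed semigroup satisfies
\[
\<P_t^Bf,g\>\gtrsim\|f\|_1\|g\|_1/V(x_0,\phi^{-1}(t)).
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{T:main}
Assume $\VD$ and $\TJ(\phi)$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\PI(\phi)$ and $\CP(\phi)$.
\item[\rm(ii)] $\PI(\phi)$ and $\Gcap(\phi)$.
\item[\rm(iii)] $\PI(\phi)$ and $\CS(\phi)$.
\item[\rm(iv)] $\NDL(\phi)$.
\end{itemize}
If $\WUJS$ holds, they are also equivalent to
\begin{itemize}
\item[\rm(v)] $\HK(\phi,J)$.
\end{itemize}
\end{theorem}

Neither hypothesis on $J$ can be omitted; see Examples \ref{ex:TJ} and \ref{ex:WUJS}. For kernels of polynomial type the estimate has a closed form.

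\begin{theorem}\label{T:poly}
Assume $\VD$. Let $\phi_j$ be a scale function with $\phi\lesssim\phi_j$, or let $\phi_j\equiv\infty$. Then
\[
\HK^*(\phi,\phi_j)\Longleftrightarrow\PI(\phi)+\J_{\phi_j}+\CP(\phi).
\]
\end{theorem}

\begin{remark}
(i) In the setting of \cite{CKW3}, take $\phi=\phi_c\wedge\phi_j$. By Theorem \ref{T:main}, conditions (i)--(v) of \cite[Theorem 1.13]{CKW3} are equivalent to those of Theorem \ref{T:poly}. The cases $\phi_j\equiv\infty$ and $\phi_j=\phi$ correspond to \cite{E} and \cite{M}. The quasi reverse volume doubling assumed in \cite[Theorem 1.7]{M} is not needed.

(ii) The number $m(t,x,y)$ is at least the smallest $n$ with $n\phi(d(x,y)/n)\le t$, which gives the usual sub-Gaussian exponent. Under the chain condition the two agree up to a constant factor in $t$. Otherwise $m$ can be much larger. On $\bR$ with $d=|x-y|^{1/2}$ and $\phi(r)=r^4$ we have $m\simeq1+d^4/t$, while the usual exponent is $(d^4/t)^{1/3}$. For diffusions, estimates in terms of chains are due to Grigor'yan and Telcs \cite{GT}.
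\end{remark}

\begin{corollary}\label{C:comp}
Assume $\VD$. Let $\sE$ and $\tilde\sE$ both satisfy $\PI(\phi)$, $\CP(\phi)$, $\TJ(\phi)$ and $\WUJS$. If $J\lesssim\tilde J$, then $p(t,x,y)\lesssim\tilde p(\Lambda t,x,y)$ for some $\Lambda\ge1$.
\end{corollary}

\subsection{Parabolic Harnack inequalities and upper bounds}

Let $\PHI(\phi)$ denote the parabolic Harnack inequality of \cite{CKW2,CKW3}. Under $\VD$ and reverse volume doubling, it is equivalent to
\begin{equation}\label{e:oldphi}
\PI(\phi)+\J_{\phi,\le}+\CS(\phi)+\UJS.
\end{equation}
This is \cite[Theorem 1.17]{CKW3} for diffusions with jumps. For pure jump forms it is \cite[Theorem 1.20]{CKW2}, with the energy on the right side of $\CS(\phi)$ restricted to an annulus.

\begin{corollary}\label{C:phi}
Under the hypotheses of either of these two theorems,
\[
\PHI(\phi)\Longleftrightarrow\PI(\phi)+\CP(\phi)+\UJS.
\]
\end{corollary}

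In contrast, Example \ref{ex:upper} shows that $\CP(\phi)$ cannot replace the cut-off Sobolev inequality in the characterizations of upper bounds, \cite[Theorem 1.14]{CKW3} and \cite[Theorem 1.15]{CKW1}. This decides all the non-local cases of the conjecture in \cite{M}.

Section \ref{S:2} collects preliminaries. Section \ref{S:3} derives functional inequalities from heat kernel estimates, and Section \ref{S:4} proves (i)$\Rightarrow$(iv) of Theorem \ref{T:main}. The two theorems are completed in Section \ref{S:5}, and Corollary \ref{C:phi} is proved in Section \ref{S:6}. Examples are in Section \ref{S:7}. \emph{From now on $\VD$ is assumed.}

\section{Preliminaries}\label{S:2}

For an open set $D$, let $\sF^D$ consist of the functions in $\sF$ that vanish q.e.\ off $D$. Let $G^D_\lambda$ be the corresponding resolvent and $\tau_D$ the exit time. We use the following standard facts \cite{CF,FOT}. Energy measures charge no polar set. An a.e.\ inequality between quasi-continuous functions on an open set holds q.e.\ there. If $J(dx,dy)=J(x,dy)\mu(dx)$, the L\'evy system formula
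\begin{equation}\label{e:levy}
\bE^x\sum_{s\le S}F(s,X_{s-},X_s)=2\,\bE^x\int_0^S\!\!\int F(s,X_s,y)J(X_s,dy)\,ds,\qquad x\in M_0,
\end{equation}
holds for stopping times $S$ and $F\ge0$ vanishing on the diagonal. Under $\bP^\mu$ restricted to $\{t<\zeta\}$, the reversed path $(X_{(t-s)-})_{s\le t}$ has the same law as $(X_s)_{s\le t}$, and there is a.s.\ no jump at a given time.

If the sets $A_i\subset U$ have bounded overlap, then $\sum_i\sE_{A_i}(f)\lesssim\sE_U(f)$. For $u\in\sF_b$ and $f\in\sF_b'$, the Leibniz rule and expansion of the jump integrand give
\begin{equation}\label{e:id}
\sE(uf)-\sE(uf^2,u)=\int u^2d\Gamma_c(f)+\int u(x)u(y)(f(x)-f(y))^2J(dx,dy).
\end{equation}
By truncation, $\PI(\phi)$ extends to $\sF'$.

\begin{lemma}\label{L:nash}
Assume $\PI(\phi)$, and let $A^s$ be the $s$-neighbourhood of a set $A$. For $f\in\sF'$ and $s>0$,
\begin{equation}\label{e:nash}
\int_Af^2d\mu\lesssim\phi(s)\sE_{A^{\kappa s}}(f)+\frac{\big(\int_{A^s}|f|\,d\mu\big)^2}{\inf_{x\in A}V(x,s)}.
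\end{equation}
For a ball $B$ of radius $r$ and $0<t\le\phi(r)$,
\begin{equation}\label{e:ultra}
\|P_t^Bf\|_\infty\lesssim(\phi(r)/t)^{d_2/\beta_1}\|f\|_1/\mu(B).
\end{equation}
\end{lemma}

\begin{proof}
Cover $A$ by the balls $B_i$ of radius $s$ centred at a maximal $s$-separated subset of $A$. To get \eqref{e:nash}, apply $\PI(\phi)$ in $\int_{B_i}f^2=\int_{B_i}(f-f_{B_i})^2+\mu(B_i)f_{B_i}^2$ and sum.

Now let $f\in L^2$ with $\|f\|_1=1$, $y(t)=\|P_t^Bf\|_2^2$ and $\gamma=d_2/\beta_1$. By \eqref{e:nash}, $y\le-C\sigma y'+b\sigma^{-\gamma}$ for all $\sigma\le\phi(r)$, where $b=C\phi(r)^\gamma/\mu(B)$. As long as $y>2b\phi(r)^{-\gamma}$ we may take $\sigma=(2b/y)^{1/\gamma}$, which gives $y'\le-cb^{-1/\gamma}y^{1+1/\gamma}$. Hence $y(t)\lesssim bt^{-\gamma}$, and \eqref{e:ultra} follows by duality.
\end{proof}

\section{Implications of heat kernel estimates}\label{S:3}

The results of this section are known in more restrictive settings; see \cite{CKW2,CKW3,GHH1}. Resolvents were used as cut-off functions in \cite{AB}. We give proofs that need no assumption on $J$.

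\subsection{$\NDL(\phi)\Longrightarrow\PI(\phi)+\Gcap(\phi)+\CS(\phi)$}

\begin{proposition}\label{P:conv}
$\NDL(\phi)$ implies $\PI(\phi)$, $\Gcap(\phi)$ and $\CS(\phi)$. Each of $\Gcap(\phi)$ and $\CS(\phi)$ implies $\CP(\phi)$.
\end{proposition}

\begin{proof}
(1) Let $B=B(x_0,r)$, $t=\phi(\eps r)$ and $f\in\sF_b$. Put $e(s)=\iint(f(x)-f(y))^2P_s^B(x,dy)\mu(dx)$. The operator $Tu=P^B_{t/n}u+(1-P^B_{t/n}1)u$ on $L^2(B)$ is symmetric and Markovian, $T1=1$, and $T^n$ dominates $P_t^B$. Since $1-\lambda^n\le n(1-\lambda)$ on $[-1,1]$,
\[
e(t)\le2\<f,(1-T^n)f\>\le2n\<f,(1-T)f\>=n\,e(t/n).
\]
Let $\chi$ be a cut-off function for $B\subset2B$. Then $P_s^B(x,dy)\le\chi(x)\chi(y)P_s(x,dy)$, so \eqref{e:id} gives
\[
\limsup_{s\to0}\frac{e(s)}{2s}\le\sE(\chi f)-\sE(\chi f^2,\chi)\le\sE_{2B}(f).
\]
Thus $e(t)\le2t\sE_{2B}(f)$. By $\NDL(\phi)$, $e(t)\gtrsim\int_{\eps^2B}(f-f_{\eps^2B})^2d\mu$. This proves $\PI(\phi)$.

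(2) Let $D=B(x_0,R+r)$, $\lambda=1/\phi(r)$ and $u=\lambda G_\lambda^D1\in[0,1]$. By $\NDL(\phi)$, $P_s^{B(x,r)}1\gtrsim1$ on $B(x,\eps^2r)$ for $s=\phi(\eps r)$, and hence for all smaller $s$. So $u\ge c$ on $B(x_0,R)$ for some $c\in(0,1)$. For $f\in\sF_b'$,
\[
\sE(uf^2,u)=\lambda\int f^2u(1-u)\,d\mu\le\lambda\int_Df^2d\mu.
\]
Thus $u/c$ gives $\Gcap(\phi)$.

Next let $B^*=B(x_0,R+2r)$. The Leibniz rule and the identity
\[
f(x)(u(x)-u(y))=(uf)(x)-(uf)(y)-u(y)(f(x)-f(y))
\]
give
\[
\int_{B^*}f^2d\Gamma(u)\le2\sE(uf)+2\int u^2d\Gamma_c(f)+2\int_{M\times B^*}u^2(x)(f(x)-f(y))^2J(dx,dy).
\]
Estimate $\sE(uf)$ by \eqref{e:id}, using $2u(x)u(y)\le u^2(x)+u^2(y)$ on $D\times D$. The function $\vp=1\wedge(u/c)$ satisfies $u\le\vp$ and $\Gamma(\vp)\le c^{-2}\Gamma(u)$. It therefore gives $\CS(\phi)$ for bounded $f$, and for all $f$ by truncation.

(3) Given $B(x,s)$, choose an admissible $x_0\in B(x,s/10)$, $R=1.1s$ and $r=0.8s$. In $\Gcap(\phi)$ take $f=1$ and use $1\wedge\vp$. In $\CS(\phi)$ take $f=1$ on $B^*$, and note that $\sE(\vp)\le2\Gamma(\vp)(B^*)$ by symmetry. Either way we obtain $\CP(\phi)$.
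\end{proof}

\subsection{From global estimates to $\NDL(\phi)$}

\begin{proposition}\label{P:glob}
Suppose that a heat kernel exists, that
\begin{equation}\label{e:rough}
p(t,x,y)\lesssim\frac1{V(x,\phi^{-1}(t))},\qquad\int_{B(x,r)^c}p(t,x,y)\mu(dy)\lesssim\frac t{\phi(r)},
\end{equation}
and that $p(t,x,y)\gtrsim1/V(x,\phi^{-1}(t))$ for $d(x,y)\le c\phi^{-1}(t)$. Then $\NDL(\phi)$ holds.
\end{proposition}

\begin{proof}
Take $B,t,f,g$ as in $\NDL(\phi)$, with $\eps\le1/2$ and $\|f\|_1=\|g\|_1=1$. Put $R_s=P_s-P_s^B\ge0$ and $u=\1_{B/2}$. For $s\le t$ we have $P_su\le b:=Ct/\phi(r)$ off $\frac34B$. Hence $w_s=(R_su-b)^+$ belongs to $\sF^B$, and
\[
\frac d{ds}\|w_s\|_2^2=-2\sE(R_su,w_s)\le0.
\]
As $w_0=0$, we get $R_su\le b$. Therefore $\|R_sf\|_1\le\<f,R_su\>+\<f,P_s(1-u)\>\lesssim t/\phi(r)$, and the same holds for $g$. With $s=t/2$,
\[
\<R_tf,g\>\le\|R_sf\|_1\|P_sg\|_\infty+\|P_sf\|_\infty\|R_sg\|_1\lesssim\frac{\eps^{\beta_1}}{V(x_0,\phi^{-1}(t))}.
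\]
For small $\eps$ this is at most half of the assumed lower bound for $\<P_tf,g\>$.
\end{proof}

\section{Implications of $\PI(\phi)$, $\CP(\phi)$ and $\TJ(\phi)$}\label{S:4}

These three conditions are assumed throughout the section.

\subsection{Localization}

Let $\delta$ be a function on $M$, bounded between positive constants, with Lipschitz constant at most $1/(100\kappa)$. Choose a maximal family of points $x_i$ such that the balls $B(x_i,\delta_i/4)$ are disjoint, where $\delta_i=\delta(x_i)$. The balls $W_i=B(x_i,\delta_i)$ cover $M$. If $8\kappa W_i$ meets $8\kappa W_j$, then $\delta_j\le\frac32\delta_i$. By $\VD$, each $8\kappa W_i$ therefore meets a bounded number of the others.

Let $\chi_i$ be the cut-off function for $W_i\subset2W_i$ given by $\CP(\phi)$, and put $\psi_i=(\chi_i-\max_{j<i}\chi_j)^+$. Only boundedly many $j$ matter here, so
\[
\sum_i\psi_i=1,\qquad0\le\psi_i\le\1_{2W_i},\qquad\sE(\psi_i)\lesssim\mu(W_i)/\phi(\delta_i).
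\]
For $g\in L^2$ with bounded support put
\[
g^\delta=\sum_ig_{W_i}\psi_i,\qquad\omega_i=\int_{8W_i}(g-g_{8W_i})^2d\mu.
\]
The sum is finite, so $g^\delta\in\sF$. Also $\|g^\delta\|_1\lesssim\|g\|_1$.

\begin{lemma}\label{L:conv}
We have
\begin{equation}\label{e:conv}
\int_{W_i}(g^\delta-g)^2d\mu\lesssim\omega_i,\qquad\sE_{3W_i}(g^\delta)\lesssim\omega_i/\phi(\delta_i).
\end{equation}
Moreover, with $Y=\{(x,y):d(x,y)\ge\delta(x)\vee\delta(y)\}$,
\begin{equation}\label{e:conv2}
\sE(g^\delta)+\int\frac{(g^\delta-g)^2}{\phi(\delta)}d\mu\lesssim\sum_i\frac{\omega_i}{\phi(\delta_i)}+\int_Y(g(x)-g(y))^2J(dx,dy).
\end{equation}
\end{lemma}

\begin{proof}
On $3W_i$ we have $g^\delta-g_{8W_i}=\sum_j(g_{W_j}-g_{8W_i})\psi_j$, summed over the boundedly many $j$ for which $2W_j$ meets $3W_i$. For these $j$ we have $W_j\subset8W_i$, so $(g_{W_j}-g_{8W_i})^2\lesssim\omega_i/\mu(W_i)$. This gives \eqref{e:conv}, and with it the bound for the integral on the left of \eqref{e:conv2}.

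Every pair outside $Y$ lies in some $3W_i\times3W_i$. So the local energy and the jumps outside $Y$ are controlled by \eqref{e:conv}. On $Y$ write $g^\delta=g+(g^\delta-g)$. By symmetry and $\TJ(\phi)$, the jump energy of $g^\delta-g$ on $Y$ is at most
\[
4\int(g^\delta-g)^2(x)\,J(x,B(x,\delta(x))^c)\,\mu(dx)\lesssim\int\frac{(g^\delta-g)^2}{\phi(\delta)}d\mu.\qedhere
\]
\end{proof}

In the rest of this section $B_s=B(x_0,s)$.

\begin{proposition}\label{P:loc}
Let $R,r>0$, $U=B_{R+r}$, and $f\in\sF'$ with $0\le f\le1$. There is $h\in\sF^{B_{R+2r}}$ with $0\le h\le1$ and $h=f$ on $B_R$ such that
\[
\|h\|_1\lesssim\int_Uf\,d\mu,\qquad\sE(h)\lesssim\sE_U(f)+\frac1{\phi(r)}\int_Uf^2d\mu.
\]
\end{proposition}

\begin{proof}
For $0<\eta<r/2$ apply Lemma \ref{L:conv} with
\[
g=f\1_U,\qquad\delta(x)=\frac{\big((d(x_0,x)-R)\vee\eta\big)\wedge r}{100\kappa}.
\]
If $d(x_0,x_i)\le R+r/2$, then $8\kappa W_i\subset U$, and $\PI(\phi)$ gives $\omega_i\lesssim\phi(\delta_i)\sE_{8\kappa W_i}(f)$. Otherwise $\delta_i\simeq r$ and $\omega_i\le\int_{8W_i}g^2d\mu$.

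In the integral over $Y$, pairs in $U\times U$ contribute at most $\sE_U(f)$. A pair in $Y$ with one point outside $U$ has length at least $r/(100\kappa)$, so $\TJ(\phi)$ applies to it. Thus the right side of \eqref{e:conv2} satisfies the asserted energy bound, uniformly in $\eta$.

The functions $g^\delta$ are therefore bounded in the Hilbert space $\sF^{B_{R+2r}}$. By \eqref{e:conv2} they converge to $f$ in $L^2(B_R)$ as $\eta\to0$. Let $h$ be a weak subsequential limit.
\end{proof}

\subsection{Caccioppoli inequality and exit times}

Call $v\in\sF_b'$ \emph{subharmonic} in $D$ if $\sE(v,h)\le0$ for all bounded $h\ge0$ in $\sF^D$. Then $(v-a)^+$ is subharmonic for every constant $a$. This follows by approximation from the inequality $\sE(F(v),h)\le\sE(v,F'(v)h)$ for smooth convex increasing $F$.

\begin{lemma}\label{L:cac}
If $0\le v\le1$ and $v$ is subharmonic in $B_{R+r}$, then $\sE_{B_R}(v)\lesssim\phi(r)^{-1}\int_{B_{R+r}}v\,d\mu$.
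\end{lemma}

\begin{proof}
Let $R\le\rho<\rho+3s\le R+r$. Put $I=B_\rho$, $O=B_{\rho+3s}$ and $b=\phi(s)^{-1}\int_{B_{R+r}}v\,d\mu$. Proposition \ref{P:loc} gives $h\in\sF^{B_{\rho+2s}}$ with $h=v$ on $I$, $\|h\|_1\lesssim\phi(s)b$ and $\sE(h)\lesssim\sE_O(v)+b$. We have
\[
0\ge\sE(v,h)=\sE_I(v)+(\sE_O-\sE_I)(v,h)+2\int_{O\times O^c}(v(x)-v(y))h(x)J(dx,dy).
\]
The last term is at least $-Cb$ by $\TJ(\phi)$. The form $\sE_O-\sE_I$ is non-negative, so the Cauchy--Schwarz and Young inequalities give
\[
\sE_I(v)\le C\big(\sE_O(v)-\sE_I(v)\big)+\tfrac12\sE_O(v)+Cb.
\]
Hence $\sE_I(v)\le\vartheta\sE_O(v)+b$, where $\vartheta=(C+\frac12)/(C+1)<1$. Choose $q<1$ with $\vartheta q^{-\beta_2}<1$, and iterate with $3s=(1-q)q^nr$, $n\ge0$. Since $\sE(v)<\infty$, summing a geometric series proves the lemma.
\end{proof}

\begin{lemma}\label{L:mv}
For each $\eps>0$ there is $\eta>0$ with the following property. If $0\le v\le1$, $v$ is subharmonic in $B=B_R$ and $v_B\le\eta$, then $v\le\eps$ on $B/2$.
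\end{lemma}

\begin{proof}
Put
\[
v_n=(v-\eps(1-2^{-n}))^+,\qquad R_n=(1+2^{-n})R/2,\qquad y_n=\frac1{\mu(B)}\int_{B_{R_n}}v_n\,d\mu\le1.
\]
Apply \eqref{e:nash} to $v_n$ with $A=B_{R_{n+1}}$ and $s=\sigma2^{-n-3}R/\kappa$, where $0<\sigma\le1$. Bound the energy by Lemma \ref{L:cac}. Since $v_{n+1}\le2^{n+1}v_n^2/\eps$, we obtain
\[
y_{n+1}\le\eps^{-1}C^{n+1}\big(\sigma^{\beta_1}y_n+\sigma^{-d_2}y_n^2\big).
\]
If $y_n>0$, take $\sigma=y_n^{1/(\beta_1+d_2)}$. Then $y_{n+1}\le2\eps^{-1}C^{n+1}y_n^{1+\beta_1/(\beta_1+d_2)}$. So $y_n\to0$ if $y_0$ is small enough.
\end{proof}

\begin{proposition}\label{P:exit}
The set $M_0$ can be chosen so that for each $\eps\in(0,1)$ there is $K\ge1/\eps$ with
\[
\bE^x\exp\big(-K\tau_{B(x,r)}/\phi(r)\big)\le\eps,\qquad x\in M_0,\ r>0.
\]
\end{proposition}

\begin{proof}
Let $B=B_r$, $\lambda=K/\phi(r)$ and $u=\lambda G_\lambda^B1$. The function $v=1-u=\bE^\cdot e^{-\lambda\tau_B}$ is subharmonic in $B$. Also, $u$ minimizes $\sE(w)+\lambda\int_B(1-w)^2d\mu$ over $w\in\sF^B$. Compare $u$ with $u\vee\chi$, where $\chi$ is the cut-off function for $B/2\subset B$ from $\CP(\phi)$. This gives
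\[
\lambda\int_{B/2}v^2d\mu\le\sE(u\vee\chi)-\sE(u)\le\sE(\chi)\lesssim\mu(B)/\phi(r).
\]
For large $K$, Lemma \ref{L:mv} yields $v\le\eps$ q.e.\ on $B/4$.

Discard the exceptional sets for rational $\eps$ and $r$ and a countable dense set of centres. Every $B(x,r)$ contains one of these balls $B$, of radius at least $r/2$, with $x\in B/4$. The claim follows after enlarging $K$.
\end{proof}

\subsection{$\PI(\phi)+\CP(\phi)+\TJ(\phi)\Longrightarrow\NDL(\phi)$}

\begin{lemma}\label{L:log}
Let $z\in\sF_b'$ with $\inf z>0$. Put $G(a)=(1/a-1)^+$ and $w=\log^+(1/z)$. If $\chi$ is a cut-off function equal to $1$ on an open set $U$, then
\[
\sE(z,G(z)\chi^2)\le\sE(\chi)-\sE_U(w).
\]
\end{lemma}

\begin{proof}
The chain rule gives
\[
d\Gamma_c(z,G(z)\chi^2)=-\chi^2d\Gamma_c(w)-2\chi(1-z)^+d\Gamma_c(w,\chi).
\]
This is at most $d\Gamma_c(\chi)$, and on $U$ it equals $-d\Gamma_c(w)$.

For the jump part let $a=z(x)>b=z(y)$, $p=\chi(x)$ and $q=\chi(y)$. The integrand is $\Delta=(a-b)(G(a)p^2-G(b)q^2)$. It vanishes if $b\ge1$. If $b<1$, it does not decrease when $a$ is replaced by $a\wedge1$. So let $b<a\le1$. Then $G(b)-G(a)=(a-b)/(ab)$, and
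\[
\Delta=ab\big[G(a)G(b)(p-q)^2-(G(a)p-G(b)q)^2\big]\le(p-q)^2.
\]
If $p=q=1$, then $\Delta=-(a-b)^2/(ab)\le-(\log a-\log b)^2$.
\end{proof}

\begin{proposition}\label{P:ndl}
For each $A\ge1$ there are $A'\ge A$ and $c>0$ with the following property. If $B=B_R$, $\phi(R)/A\le t\le A\phi(R)$, and $f,g\ge0$ vanish off $AB$, then
\[
\<P_t^{A'B}f,g\>\ge c\|f\|_1\|g\|_1/\mu(B).
\]
In particular $\NDL(\phi)$ holds.
\end{proposition}

\begin{proof}
Constants may depend on $A$. We may assume that $f$ and $g$ are bounded with integral one. By Proposition \ref{P:exit} we can fix $A_1\ge A$ so that $U=A_1B$ satisfies $P_t^U1\ge1/2$ on $AB$ and $t\le\phi(A_1R)$. Put $D=2\kappa U$, $I=[t/3,2t/3]$ and $b=1/(4\mu(U))$.

For $s\in I$ we have $\int P_s^Uf\,d\mu\ge1/2$, and $P_s^Uf\lesssim1/\mu(U)$ by \eqref{e:ultra}. Hence $P_s^Df\ge b$ on a subset of $U$ of measure at least $c\mu(U)$. For small $\eta>0$ put
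\[
z_s=\eta+P_s^Df/b,\qquad w_s=\log^+(1/z_s),\qquad L=\log(1/\eta).
\]
Since $w_s$ vanishes on that subset, $\PI(\phi)$ gives $\int_Uw_s^2\,d\mu\lesssim t\,\sE_{\kappa U}(w_s)$.

Let $\Phi(a)=\int_a^\infty G$, so that $0\le\Phi(z_s)\le L$. Let $\chi$ be the cut-off function for $\kappa U\subset D$ from $\CP(\phi)$. By Lemma \ref{L:log},
\[
\frac d{ds}\int\Phi(z_s)\chi^2d\mu=\sE(z_s,G(z_s)\chi^2)\le\sE(\chi)-\sE_{\kappa U}(w_s).
\]
Integrating over $I$, we find
\[
\int_I\int_Uw_s^2\,d\mu\,ds\lesssim(L+1)\,t\mu(U).
\]
Where $P_s^Df<\eta b$ we have $w_s>L-\log2$. So we can fix $\eta$ such that $P_s^Df\ge\eta b$ on at least two thirds of $I\times U$. The same holds for $P_{t-s}^Dg$. Therefore
\[
\<P_t^Df,g\>=\frac3t\int_I\<P_s^Df,P_{t-s}^Dg\>\,ds\ge\tfrac13(\eta b)^2\mu(U).
\]
This is the assertion with $A'=2\kappa A_1$. Taking $A=1$ and $R=\phi^{-1}(t)$ gives $\NDL(\phi)$ with $\eps=1/A'$.
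\end{proof}

Under reverse volume doubling, and with $\Gcap(\phi)$ in place of $\CP(\phi)$, a lower bound of this kind is in \cite{GHH2}.

\section{Characterizations of two-sided heat kernel estimates}\label{S:5}

\subsection{The kernels $k_t$ and the lower bound}

\begin{lemma}\label{L:k}
Assume $\TJ(\phi)$. Then $\int k_t(x,y)\mu(dy)\le C_0$ for some $C_0\ge1$. The bounds \eqref{e:rough} hold with $k_t$ in place of $p$. For small $\theta$ they also hold with $H_\theta$ in place of $p$.
\end{lemma}

\begin{proof}
Let $\rho=\phi^{-1}(t)$. If $d(x,y)>4\rho$, then $J(B(x,\rho)\times B(y,\rho))\lesssim V(y,\rho)/t$. Hence $k_t(x,y)\lesssim1/V(x,\rho)$. For $r\ge4\rho$, Fubini's theorem and $\VD$ give
\[
\int_{d(x,y)>r}k_t(x,y)\mu(dy)\lesssim\frac t{V(x,\rho)}\int_{B(x,\rho)}J(z,B(z,r/2)^c)\mu(dz)\lesssim\frac t{\phi(r)}.
\]
The case $r=4\rho$ gives $C_0$, which in turn gives the tail bound for $r\le4\rho$.

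It follows that $k_{t/n}^n(x,y)\lesssim C_0^nn^{d_2/\beta_1}/V(x,\phi^{-1}(t))$. A chain of $n$ steps that leaves $B(x,r)$ has a step of length at least $r/n$. So $\int_{B(x,r)^c}k^n_{t/n}(x,y)\mu(dy)\lesssim C_0^nn^{\beta_2}t/\phi(r)$. Multiply by $\theta^n$ and sum over $n$.
\end{proof}

\begin{proposition}\label{P:low}
Assume $\PI(\phi)$, $\CP(\phi)$ and $\TJ(\phi)$. There is $c>0$ such that $P_t(x,dy)\mu(dx)\ge c\,k_t(x,y)\mu(dy)\mu(dx)$. The same holds with $H_\theta(t,x,y)$ in place of $c\,k_t(x,y)$ when $\theta\le c$.
\end{proposition}

\begin{proof}
Let $\rho=\phi^{-1}(t)$. Let $f,g\ge0$ have integral one and vanish off $B(x_0,\rho)$ and $B(y_0,\rho)$ respectively. It suffices to show that $\<f,P_tg\>\gtrsim\<f,k_tg\>$. Take $A'$ from Proposition \ref{P:ndl} with $A=3$. If $d(x_0,y_0)<3A'\rho$, use that proposition with a larger $A$, together with $k_t(x,y)\lesssim1/V(x,\rho)$.

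Otherwise let $D=B(x_0,A'\rho)$. The strong Markov property at $\tau_D$, formula \eqref{e:levy} and Proposition \ref{P:ndl} give
\begin{align*}
\<f,P_tg\>&\ge2\int_{t/3}^{2t/3}\!\int_{D\times D^c}P_s^Df(z)P_{t-s}g(w)J(dz,dw)\,ds\\
&\gtrsim\frac{tJ(B(x_0,2\rho)\times B(y_0,2\rho))}{V(x_0,\rho)V(y_0,\rho)}\gtrsim\<f,k_tg\>.
\end{align*}
The last assertion follows from $P_t=(P_{t/n})^n$.
\end{proof}

\subsection{The upper bound}

In this subsection we assume $\PI(\phi)$, $\CP(\phi)$, $\TJ(\phi)$ and $\WUJS$. Let $\eps$ and $K$ be as in Proposition \ref{P:exit}. For $\rho>0$ and Borel $f\ge0$ put
\[
af(x)=f_{B(x,\rho)},\qquad Tf(x)=\bE^x\big[e^{-K\tau/\phi(\rho)}f(X_\tau)\big],\qquad\tau=\tau_{B(x,\rho)}.
\]

\begin{lemma}\label{L:step}
If $\phi(3\rho)\le\sigma\le A\phi(\rho)$, then $Taf\le C_A\,\eps\,ak_\sigma f$ on $M_0$. The constant $C_A$ does not depend on $\eps$, $K$ or $\rho$.
\end{lemma}

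\begin{proof}
Split according to whether $X_\tau\in B(x,2\rho)$. By Proposition \ref{P:exit}, formula \eqref{e:levy} and $K\ge1/\eps$,
\[
Taf(x)\le\eps\sup_{B(x,2\rho)}af+2\eps\sup_{z\in B(x,\rho)}\phi(\rho)\int_{B(x,2\rho)^c}af(w)J(z,dw).
\]
It suffices to bound each supremum by $C_Ak_\sigma f(x')$ for every $x'\in B(x,\rho)$. Put $\rho'=\phi^{-1}(\sigma)$, so that $3\rho\le\rho'\le C_A\rho$. The first supremum is at most $CV(x,\rho)^{-1}\int_{B(x,3\rho)}f\,d\mu$, which has the required bound.

For the second, Fubini's theorem and $\VD$ reduce the claim to
\[
\frac{\phi(\rho)J\big(z,B(y,\rho)\setminus B(x,2\rho)\big)}{V(y,\rho)}\le C_Ak_\sigma(x',y),\qquad y\in M.
\]
If $d(x',y)\le4\rho'$, this follows from $\TJ(\phi)$. Otherwise $d(z,y)>10\rho$. It then follows from $\WUJS$, because $B(z,\rho)\times B(y,2\rho)\subset B(x',\rho')\times B(y,\rho')$.
\end{proof}

Fix $t>0$. Define the successive exit times and their number by
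\[
S_0=0,\qquad S_{i+1}=\inf\{s>S_i:X_s\notin B(X_{S_i},\rho)\},\qquad N_\rho(s)=\max\{i:S_i\le s\}\quad(s<\zeta).
\]
For $x\in M_0$ and $\sigma$ as in Lemma \ref{L:step}, the strong Markov property gives
\begin{align}
\bP^x(N_\rho(t)\ge i,\ t<\zeta)&\le e^{Kt/\phi(\rho)}\eps^i,\label{e:count}\\
\bE^x[af(X_{S_i});S_i\le t]&\le e^{Kt/\phi(\rho)}(C_A\eps)^i\,ak_\sigma^if(x).\label{e:iter}
\end{align}

We also need a count that is invariant under time reversal. For an interval $I\subset[0,t]$, let $O_r(I)$ be the largest $i$ for which there are $s_0<\dots<s_i$ in $I\cap t\bQ$ with $d(X_{s_{l-1}},X_{s_l})\ge r$ for all $l$. For $s\in t\bQ\cap[0,t]$,
\begin{equation}\label{e:ON}
O_{2\rho}([0,s])\le N_\rho(s)\le O_{\rho/2}([0,s]).
\end{equation}
Indeed, positions at two times in the same interval $[S_i,S_{i+1})$ are less than $2\rho$ apart, which gives the first inequality. For the second, approximate the $S_i$ from the right by points of $t\bQ$.

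\begin{proposition}\label{P:up}
A heat kernel exists. For every $\theta\in(0,1)$ there are $C,\Lambda\ge1$ such that $p(t,x,y)\le CH_\theta(\Lambda t,x,y)$.
\end{proposition}

\begin{proof}
We estimate $\<f,P_tg\>=\bE^\mu[f(X_0)g(X_t);t<\zeta]$ for bounded $f,g\ge0$ with bounded support. The number $\eps$ is chosen in step (4). Constants written $C_K$ may depend on $\eps$, $K$ and $\theta$. Other constants do not.

(1) \emph{The scale of a path.} For $\ell\ge0$ put
\[
r_\ell=4^{-\ell}\phi^{-1}(t),\qquad b_\ell=Kt/\phi(r_\ell).
\]
Then $b_0=K$, $b_\ell\gtrsim4^{\ell\beta_1}$ and $b_{\ell-1}\ge c_0b_\ell$ for some $c_0>0$. By \eqref{e:ON} and \eqref{e:count},
\[
\bP^x\big(O_{r_\ell}([0,t])>b_\ell,\ t<\zeta\big)\le(C\eps)^{b_\ell}.
\]
This tends to zero if $\eps$ is small. So almost every path with $t<\zeta$ has a first index $\ell$ with $O_{r_\ell}([0,t])\le b_\ell$.

Consider a path with first index $\ell$. Put $\rho=2r_\ell$ and $h=t/(\lfloor b_\ell\rfloor+1)$. At least one of the intervals $I_j=[jh,(j+1)h]$, $0\le j\le b_\ell$, has $O_\rho(I_j)=0$. Otherwise each $I_j$ would contain two times with positions at least $2r_\ell$ apart. Starting from $X_0$, we could then choose in each interval a position at distance at least $r_\ell$ from the previous choice. This would give $O_{r_\ell}([0,t])>b_\ell$.

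During such an interval $I_j$ the path stays in $B(X_{jh},2\rho)$. Let $\hat N_\rho$ be the exit count of the reversed path, and set
\[
i'=N_\rho(jh),\qquad i''=\hat N_\rho(t-(j+1)h),\qquad n=i'+i''+3.
\]
By \eqref{e:ON}, $i',i''\le b_\ell$. In a sequence counted by $O_{2\rho}([0,t])$, no step lies inside $I_j$, and at most two steps straddle its endpoints. As $2\rho=r_{\ell-1}$, for $\ell\ge1$ the minimality of $\ell$ and \eqref{e:ON} give
\[
b_{\ell-1}<O_{2\rho}([0,t])\le i'+i''+2.
\]
Thus
\begin{equation}\label{e:window}
n\le5b_\ell,\qquad\text{and}\qquad n\ge c_0b_\ell\quad\text{if }\ell\ge1.
\end{equation}
For integers $j,i',i''\in[0,b_\ell]$ satisfying \eqref{e:window}, let $\Omega=\Omega(\ell,j,i',i'')$ be the event that $t<\zeta$, that the two exit counts equal $i'$ and $i''$, and that the path stays in $B(X_{jh},2\rho)$ during $I_j$. These events cover $\{t<\zeta\}$ up to a null set.

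(2) \emph{The time step.} Choose $C_1$ so that $5\phi(6r)\le C_1\phi(r)$ for all $r$. Put $\Lambda=C_1K$ and $\sigma=\Lambda t/n$. By \eqref{e:window}, $\phi(3\rho)\le\sigma\le A\phi(\rho)$, where $A=C_1/c_0$ if $\ell\ge1$, and $A=\Lambda$ if $\ell=0$. Note that $A$ does not depend on $K$ when $\ell\ge1$.

(3) \emph{One event.} Let
\[
\nu'(dz)=\int f(x)\,\bP^x\big(X_{jh}\in dz,\ N_\rho(jh)=i'\big)\mu(dx).
\]
Define $\nu''$ in the same way from $g$, $t-(j+1)h$ and $i''$. Both measures are absolutely continuous with respect to $\mu$. We have $\phi(r_\ell)/(2K)\le h\le\phi(r_\ell)$. So \eqref{e:ultra} shows that, for a.e.\ $z$, the measure $\bP^z(X_h\in dw,\ h<\tau_{B(z,2\rho)})$ has a density bounded by $C_KQ(z,w)$, where
\[
Q(z,w)=\1_{\{d(z,w)<2\rho\}}/V(z,\rho).
\]
Use the Markov property at the two ends of $I_j$, and reverse the last piece of the path. This gives
\[
\bE^\mu[f(X_0)g(X_t);\Omega]\le C_K\iint Q(z,w)\,\nu'(dz)\nu''(dw).
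\]

On $\{N_\rho(jh)=i'\}$, the point $z=X_{jh}$ is within $\rho$ of $z'=X_{S_{i'}}$. Likewise $w$ is within $\rho$ of the last exit position $w'$ of the second path. Points of $B(z',\rho)$ and $B(w',\rho)$ are less than $6\rho$ apart when $Q(z,w)\ne0$. So $Q(z,w)$ is at most $C_A$ times the mean of $k_\sigma$ over $B(z',\rho)\times B(w',\rho)$. Apply \eqref{e:iter} to each of the two paths, and use $a\le C_Ak_\sigma$ and the symmetry of $k_\sigma$. We obtain
\begin{equation}\label{e:event}
\bE^\mu[f(X_0)g(X_t);\Omega]\le C_Ke^{2b_\ell}(C_A\eps)^{n-3}\<f,k_{\Lambda t/n}^ng\>.
\end{equation}

(4) \emph{Summation.} With $A=C_1/c_0$, fix $\eps$ small enough for step (1) and such that $e^{2/c_0}C_A\eps\le\theta/2$. This also fixes $K$ and $\Lambda$. For $\ell\ge1$, \eqref{e:window} shows that the right side of \eqref{e:event} is at most
\[
C_K2^{-c_0b_\ell}\<f,H_\theta(\Lambda t)g\>.
\]
For $\ell=0$ the same bound holds because $n\le5K$. There are at most $(b_\ell+1)^3$ events with index $\ell$, and $\sum_\ell(b_\ell+1)^32^{-c_0b_\ell}$ is bounded uniformly in $t$. Hence $\<f,P_tg\>\le C_K\<f,H_\theta(\Lambda t)g\>$. For small $\theta$ the kernel $H_\theta$ is locally bounded by Lemma \ref{L:k}. So $P_t$ has a density, and the estimate follows.
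\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Proposition \ref{P:ndl} gives (i)$\Rightarrow$(iv). Proposition \ref{P:conv} gives (iv)$\Rightarrow$(ii)$\Rightarrow$(i) and (iv)$\Rightarrow$(iii)$\Rightarrow$(i). Under $\WUJS$, Propositions \ref{P:low} and \ref{P:up} give (i)$\Rightarrow$(v). Finally, (v) implies $p(t,x,y)\ge\theta k_t(x,y)$, and it implies \eqref{e:rough} by Lemma \ref{L:k}. So (iv) follows from Proposition \ref{P:glob}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:comp}]
We have $k_t\le C\tilde k_t$, so $H_\theta\le\tilde H_{C\theta}$. Apply Theorem \ref{T:main} to both forms with $\theta$ small.
\end{proof}

\subsection{From $\HK(\phi,J)$ to $\HK^*(\phi,\phi_j)$}

\begin{proof}[Proof of Theorem \ref{T:poly}]
Write $r=d(x,y)$, $V_t=V(x,\phi^{-1}(t))$ and $j_t=t/(V(x,r)\phi_j(r))$.

(1) Assume $\PI(\phi)+\J_{\phi_j}+\CP(\phi)$. Then $\TJ(\phi)$ and $\WUJS$ hold, and hence so does $\HK(\phi,J)$. Moreover $k_t(x,y)\simeq j_t$ when $r>4\phi^{-1}(t)$.

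Fix $n$, put $\rho=\phi^{-1}(t/n)$, and consider a chain $x=x_0,\dots,x_n=y$. Let $s=d(x_{i-1},x_i)$ be the length of its longest step. If $s\le4\rho$, then $n\ge m(Ct,x,y)$ and $k_{t/n}(x_0,x_1)\lesssim n^{d_2/\beta_1}/V_t$. If $s>4\rho$, then $r\le ns$ and $d(x,x_{i-1})\le ns$. Hence $k_{t/n}(x_{i-1},x_i)\lesssim n^\gamma j_t$ for some $\gamma\ge d_2/\beta_1$. Integrating the other $n-1$ factors and summing over $i$, we get
\[
k_{t/n}^n(x,y)\lesssim n^{\gamma+1}C_0^n\big(\1_{\{n\ge m(Ct,x,y)\}}/V_t+j_t\big).
\]
For small $\theta$, this and Lemma \ref{L:k} give $H_\theta(t,x,y)\lesssim p^*(Ct,x,y)$. The upper bound follows.

For the lower bound, the term $n=1$ gives $H_\theta\gtrsim V_t^{-1}\wedge j_t$. If $n=m(t,x,y)<\infty$, integrate over the balls $B(x_i,\rho)$ along a chain realizing it. This gives $k_{t/n}^n(x,y)\ge c^n/V_t$. So $H_\theta\ge e^{-Lm(t,x,y)}/V_t$ for some integer $L$. Choose $c'>0$ so that $L\phi^{-1}(c's)\le\phi^{-1}(s)$ for all $s$. Merging the steps of a chain in blocks of $L$ shows that
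\[
m(t,x,y)\le m(c't,x,y)/L+1.
\]
Hence $H_\theta(t,x,y)\gtrsim p^*(c't,x,y)$.

(2) Assume $\HK^*(\phi,\phi_j)$. We have $m(t,x,y)\ge r/\phi^{-1}(t)$ and $\phi\lesssim\phi_j$. Therefore $p(t,x,y)\lesssim V_t^{-1}\wedge t/(V(x,r)\phi(r))$, which implies \eqref{e:rough}. Also $m(t,x,y)=1$ for $r\le\phi^{-1}(t)$. So Propositions \ref{P:glob} and \ref{P:conv} give $\PI(\phi)$ and $\CP(\phi)$.

For $f,g\ge0$ in $\sF\cap C_c(M)$ with disjoint supports,
\[
2\int f(x)g(y)J(dx,dy)=-\sE(f,g)=\lim_{t\to0}t^{-1}\<f,P_tg\>.
\]
The term $e^{-m}/V_t$ is $o(t)$ uniformly on compact sets off the diagonal. This gives $\J_{\phi_j}$.
\end{proof}

\section{Characterization of parabolic Harnack inequalities}\label{S:6}

\begin{proof}[Proof of Corollary \ref{C:phi}]
By step (3) of the proof of Proposition \ref{P:conv}, either version of \eqref{e:oldphi} implies $\CP(\phi)$.

Conversely, assume $\PI(\phi)+\CP(\phi)+\UJS$. With $r=d(x,y)/4$, a cut-off function for $B(x,r)\subset B(x,2r)$ shows that $J(B(x,r)\times B(y,r))\lesssim V(x,r)/\phi(r)$. Applying $\UJS$ in each variable gives $\J_{\phi,\le}$, and hence $\TJ(\phi)$. Theorem \ref{T:main} now gives $\CS(\phi)$.

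It remains to pass to the annulus version in the pure jump case. Let $s=r/20$, and let $\{x_i\}$ be a maximal $s$-separated subset of $B(x_0,R+r/2)$. Put $\vp=\max_i\vp_i$, where $\vp_i$ is the cut-off function for $B(x_i,s)\subset B(x_i,2s)$ built in Proposition \ref{P:conv}. Suppose $d(x,y)<s$ and $\vp(x)\ne\vp(y)$. Then $|\vp(x)-\vp(y)|\le|\vp_i(x)-\vp_i(y)|$ for some $i$ with
\[
x,y\in B(x_i,3s)\subset U:=B(x_0,R+r)\setminus B(x_0,R).
\]
Sum the inequalities for these $\vp_i$, and use $\TJ(\phi)$ for longer jumps. This gives the required bound $\int_{B^*}f^2d\Gamma(\vp)\lesssim\sE_U(f)+\phi(r)^{-1}\int_{B^*}f^2d\mu$.
\end{proof}

\section{Examples and applications}\label{S:7}

\noindent{\bf Example \ref{ex:stable} (continued).}
Let $\phi(r)=r^\alpha$. Conditions $\TJ(\phi)$ and $\WUJS$ hold, and Lipschitz cut-off functions give $\CP(\phi)$.

To prove $\PI(\phi)$, choose sets $\Sigma_1,\dots,\Sigma_d$ of positive $\sigma$-measure such that $|\det(\xi_1,\dots,\xi_d)|\ge c$ whenever $\xi_i\in\Sigma_i$. For $x,y$ in a ball $B$ of radius $r$ write $y-x=\sum s_i\xi_i$ with $|s_i|\le Cr$. Telescoping gives
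\[
\int_B\int_B(f(x)-f(y))^2dx\,dy\lesssim r^{d-1}\sum_i\int_{CB}\int_{-Cr}^{Cr}(f(z+s\xi_i)-f(z))^2ds\,dz.
\]
Averaging over the $\xi_i$ yields $\PI(\phi)$. So $\HK(\phi,J)$ holds, and it remains to evaluate $H_\theta$. The main point is that
\begin{equation}\label{e:pi}
\pi^{*(d+1)}\le(d+1)2^{d(1+\alpha)}\,\pi^{*d}.
\end{equation}
To see this, fix directions $\xi_0,\dots,\xi_d$ and a non-trivial relation $\sum c_i\xi_i=0$. Consider the set of $(r_0,\dots,r_d)$ on which the index $j$ maximizes $|c_i|/(1+|r_i|)$. On this set,
\[
\sum_ir_i\xi_i=\sum_{i\ne j}r_i'\xi_i,\qquad r_i'=r_i-r_jc_i/c_j,\qquad1+|r_i'|\le2(1+|r_i|).
\]
For fixed $r_j$, the change of variables to $(r_i')_{i\ne j}$ is a translation. The original density is at most $2^{d(1+\alpha)}$ times the density at the new point. Integrate out $r_j$, sum over $j$ and average over the directions to get \eqref{e:pi}.

Put $q(z)=\pi^{*d}(B(z,1))$ and $q_t(z)=t^{-d/\alpha}q(t^{-1/\alpha}z)$. The measure $\pi^{*d}$ has full support. So for fixed $a>0$ and bounded $v$, \eqref{e:pi} gives
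\[
\pi^{*d}(B(z,a))\gtrsim\pi^{*2d}(B(z,a))\gtrsim\pi^{*d}(B(z+v,a/2)).
\]
Covering larger balls by smaller ones, and using \eqref{e:pi} again, we conclude that
\begin{equation}\label{e:q}
\pi^{*d}(B(z+v,a))\simeq q(z),\qquad\1_{\{|z|\le4\}}+\pi(B(z,2))\lesssim q(z),\qquad\pi*q\lesssim q.
\end{equation}
Each fixed dilate of $\pi$ is comparable to $\pi$, so $q_{\Lambda t}\simeq q_t$. By scaling, it now suffices to prove $H_\theta(1,x,y)\simeq q(y-x)$.

Let $\rho=n^{-1/\alpha}$. For $|z|>4$ we have $k_{1/n}(x,x+z)\lesssim\rho^{-d}\pi(B(z,2\rho))$. With Lemma \ref{L:k} and \eqref{e:q}, this gives
\[
k_{1/n}(x,y)\le Cn^{d/\alpha}q(y-x),\qquad\int k_{1/n}(x,w)q(y-w)\,dw\le Cq(y-x),
\]
uniformly in $n$. Hence $k_{1/n}^n(x,y)\le C^nn^{d/\alpha}q(y-x)$, which is the upper bound for small $\theta$. For $n=d$ we have $k_{1/d}(x,x+z)\gtrsim\pi(B(z,\rho))$ for all $z$. Therefore $k_{1/d}^d(x,x+z)\gtrsim\pi^{*d}(B(z,\rho/2))\simeq q(z)$. This proves \eqref{e:stable}. \qed

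\begin{example}[\bf Diffusions with polynomial jump tails]
Let $(\sE^{(c)},\sF)$ be a strongly local regular form satisfying $\PI(\phi_c)$ and $\CP(\phi_c)$. Add a jump kernel satisfying $\J_{\phi_j}$, where $\phi_j$ is any scale function with
\[
\frac1{\phi(r)}:=\frac1{\phi_c(r)}+\int_0^\infty\Big(1\wedge\frac{\phi_c(s)}{\phi_c(r)}\Big)\frac{ds}{s\phi_j(s)}<\infty.
\]
Then the sum satisfies $\HK^*(\phi,\phi_j)$. Effective scales of this type appear in \cite{BKKL,CDW}. The case $\phi_c=r^\beta$, $\phi_j=r^\alpha$ with $\alpha<\beta$ is treated by subordination in \cite[Example 7.2]{CKW3}, where a direct proof is asked for.

Clearly $\phi\lesssim\phi_j$. Also $\phi$ is a scale function; for the lower bound on $\phi(R)/\phi(r)$, split the integral at $\sqrt{Rr}$. Put
\[
D_s(f;A)=\iint_{A\times A}\frac{\1_{\{d(x,y)<s\}}}{V(x,s)}(f(x)-f(y))^2\mu(dx)\mu(dy).
\]
The jump part of $\sE_A(f)$ is comparable to $\int_0^\infty D_s(f;A)\frac{ds}{s\phi_j(s)}$. By $\PI(\phi_c)$,
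\[
D_s(f;M)\lesssim\big(\phi_c(s)\sE^{(c)}(f)\big)\wedge\|f\|_2^2.
\]
So the sum is a regular form on $\sF$, and the cut-off functions of $\CP(\phi_c)$ give $\CP(\phi)$.

Let $B$ have radius $r\ge s$. Apply \eqref{e:conv} to $\sE^{(c)}$ with $g=f\1_{2\kappa B}$ and $\delta\equiv s/16$. Then apply $\PI(\phi_c)$ to $g^\delta$. This gives
\[
\int_B(f-f_B)^2d\mu\lesssim\frac{\phi_c(r)}{\phi_c(s)}D_s(f;2\kappa B).
\]
Multiply by $\phi_c(s)/(s\phi_c(r)\phi_j(s))$, integrate over $s<r$, and combine with $\PI(\phi_c)$. The result is $\PI(\phi)$, so Theorem \ref{T:poly} applies.
\end{example}

\begin{example}[\bf $\TJ(\phi)$ cannot be omitted]\label{ex:TJ}
On $\bR^3$, with $\phi(r)=r^2$, add a jump part to $\int|\nabla f|^2$. Fix $e$ with $|e|=3$. Let $J(x,y)=J(y,x)=|x|^{-2}$ for $x\in B=B(0,1)$ and $y\in B(e,1)$, and let $J=0$ otherwise. By Hardy's inequality $\sE(f)\simeq\int|\nabla f|^2$, so $\PI(\phi)$ and $\CP(\phi)$ hold. Let $f$ be the uniform probability density on $B(0,\eta)$. If $\NDL(\phi)$ held, \eqref{e:levy} would give
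\[
1\gtrsim\int_0^\infty\!\!\int_BP_t^Bf(y)\,|y|^{-2}dy\,dt\gtrsim\int_{\eta^2/\eps^2}^{\eps^2}\frac{dt}t.
\]
This is false for small $\eta$.
\end{example}

\begin{example}[\bf $\WUJS$ cannot be omitted]\label{ex:WUJS}
Start again from $\int|\nabla f|^2$ on $\bR^3$. For $i\ge10$ choose points with $|x_i-y_i|=i$, the $i$-th pair being at distance at least $10i$ from all other pairs. Let $J=i^{-5}$ on $B(x_i,1/i)\times B(y_i,1)$ and on its transpose, and let $J=0$ otherwise. Since $\sup_x\int|x-y|^2J(x,y)\,dy<\infty$, conditions $\PI(\phi)$, $\CP(\phi)$ and $\TJ(\phi)$ hold.

Let $x\in B(x_i,1/i)$ and $y\in B(y_i,1)$. Proposition \ref{P:low} at the times $i^{-2}$ and $1-i^{-2}$ gives $p(1,x,y)\gtrsim i^{-7}$. Now fix $\Lambda$ and a small $\theta$, and let $i$ be large. The terms of $H_\theta(\Lambda,x,y)$ with $n>i$ are $O(e^{-i})$. If $n\le i$, a chain from $x$ to $y$ has a step longer than $4(\Lambda/n)^{1/2}$. The first such step starts within $i/2$ of $x_i$. Its weight is $O(n^2i^{-8})$, because the $i$-th pair has $J$-mass $O(i^{-8})$. Hence $H_\theta(\Lambda,x,y)\lesssim i^{-8}$, and $\HK(\phi,J)$ fails.
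\end{example}

\begin{example}[\bf $\CP(\phi)$ does not suffice for upper bounds]\label{ex:upper}
The Faber--Krahn inequality $\FK(\phi)$ states that, for some $\gamma>0$,
\[
\|f\|_2^2\lesssim\phi(r)\big(\mu(D)/V(x,r)\big)^\gamma\sE(f)\qquad\text{for open }D\subset B(x,r)\text{ and }f\in\sF^D.
\]
We show that $\FK(\phi)+\J_{\phi_j,\le}+\CP(\phi)$ does not even imply $p(t,x,y)\lesssim1/V(x,\phi^{-1}(t))$. As in the strongly local example of \cite{GSYZ}, we place a thin fast space next to a slow one.

Let $G$ be the one-sided Sierpi\'nski gasket graph, and let $L$ be one of the two sides issuing from its corner $o$. The graph $G$ has volume growth $r^\alpha$ and satisfies $\PI(r^\beta)$ and $\CP(r^\beta)$, with $\alpha=\log_23$ and $\beta=\log_25$ \cite{J,BB}. Let $G'=(G\times\{0\})\cup(L\times\{1\})$, with the metric inherited from $G\times\{0,1\}$. Its edges are those of the two sheets, together with one edge joining the two copies of $o$. Let $M=G'\times\mathbb T$, where $\mathbb T$ is the circle of length one, with the maximum metric and the product measure. Then $V(x,r)\simeq V(r):=r\vee r^\alpha$. For $a\in\{0,1\}$ put
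\begin{align*}
\sE(f)={}&\sum_u\Big(a\int|\partial_sf(u,s)|^2ds+\iint\frac{(f(u,s)-f(u,s'))^2}{d(s,s')^2}ds\,ds'\Big)\\
&+\sum_{u\sim v}\iint(f(u,s)-f(v,s'))^2ds\,ds'.
\end{align*}
Let $\phi_c(r)=r^2$ and $\phi_j(r)=r$ for $r\le1$, and $\phi_c(r)=\phi_j(r)=r^\beta$ for $r\ge1$. The case $a=1$, $\phi=\phi_c$ lies in the setting of \cite{CKW3}. The case $a=0$, $\phi=\phi_j$ lies in that of \cite{CKW1}. In both cases $\J_{\phi_j,\le}$ holds.

The first sheet satisfies $\PI(\phi)$ and $\CP(\phi)$. The second has volume growth $r$ and satisfies $\PI(\phi_1)$ and $\CP(\phi_1)$, where $\phi_1=\phi$ on $(0,1]$ and $\phi_1(r)=r^2$ for $r\ge1$.

We check $\CP(\phi)$ on $M$. For $r\le10$ use Lipschitz functions. For $r>10$, one of the annuli with radii $(r,1.4r)$ and $(1.6r,2r)$ misses both circles over $o$. Cut off across that annulus on each sheet, using the maximum of boundedly many cut-off functions. The joining edge then costs nothing. The second sheet costs $O(1/r)$, and $1/r\le r^{\alpha-\beta}$.

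For $\FK(\phi)$ let $v=\mu(D)$, and let $v_1\lesssim v\wedge r$ be the measure of the part of $D$ in the second sheet. Apply \eqref{e:nash} on each sheet, choosing $s$ so that its last term can be absorbed. This gives
\[
\|f\|_2^2\lesssim\big(\phi(V^{-1}(v))+\phi_1(v_1)\big)\sE(f).
\]
Since $\phi/V$ is non-decreasing, $\phi(V^{-1}(v))\lesssim\phi(r)v/V(r)$. With $\gamma=(\beta-2)/\alpha<1$ we also have
\[
\phi_1(v_1)\lesssim\phi_1(r)(v_1/r)^\gamma\lesssim\phi(r)(v/V(r))^\gamma.
\]
So $\FK(\phi)$ holds.

The $G'$-coordinate of $X$ is a continuous-time simple random walk. Start it far out on the second sheet. With probability at least $1/2$, $X_t$ then lies in a fixed set of measure $O(t^{1/2})$. Since $\alpha/\beta>1/2$, the bound $p(t,x,y)\lesssim t^{-\alpha/\beta}$ fails for large $t$.
\end{example}

\end{document}
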